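\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremM}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\QZ}{\mathbb Q_p/\mathbb Z_p}
\newcommand{\Lotimes}{\otimes^{\mathbb L}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
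\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\height}{ht}

\title{Depth and local cohomological dimension for arbitrary regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be an ideal in a $d$-dimensional regular local ring $R$. We show that $\cd(I)\leq d-3$ whenever $\depth(R/I)\geq 3$, and that in mixed characteristic $\cd(I)\leq d-4$ whenever $\depth(R/I)\geq 4$. No assumption on ramification or finite generation is made. This answers a question of Ma and completes the proof of a conjecture of Varbaro. We also prove the Peskine--Szpiro inequality $\cd(I)\leq d-\depth(R/I)$ in mixed characteristic $(0,p)$ for all ideals containing a power of $p$.
\end{abstract}

\maketitle

\section{Introduction}

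Let $R$ be a regular local ring of dimension $d$ and let $I$ be a proper ideal. We write
\[
\cd(I)=\sup\{j\mid H_I^j(R)\neq 0\}
\]
for its local cohomological dimension. This paper concerns the implication
\begin{equation*}
\tag{$*_g$}
\depth(R/I)\geq g\ \Longrightarrow\ \cd(I)\leq d-g .
\end{equation*}

For $g=1$ it follows from Hartshorne--Lichtenbaum vanishing \cite{Har68}. For $g=2$ it follows from Hartshorne's connectedness theorem \cite{Har62} and the second vanishing theorem. The latter is due to Ogus \cite{Ogu73} and Peskine--Szpiro \cite{PS73} for rings containing a field, to Zhang \cite{Zha} in unramified mixed characteristic, and to Scheffelin \cite{Sch26} in the ramified case.

For larger $g$ the characteristic matters. In characteristic $p>0$, Peskine and Szpiro \cite{PS73} proved $(*_g)$ for every $g$. In equal characteristic zero $(*_4)$ is false. Varbaro \cite{Var13} proved $(*_3)$ for graded ideals and conjectured it for all regular local rings containing a field. Dao and Takagi \cite{DT16} confirmed this for rings essentially of finite type over a field; the general case is listed as open in \cite[Conjecture 2.15]{WZ21}.

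In mixed characteristic $(0,p)$, Ma \cite{Ma26} recently showed that if $R$ is unramified, then $H_I^j(R)$ is a $\Q$-vector space for $j>d-\depth(R/I)$. He deduced $(*_3)$ for unramified $R$, and $(*_4)$ for unramified $R$ essentially of finite type over a DVR. He then asked whether $(*_3)$ holds for ramified $R$. Such rings have few differential operators, and their local cohomology can have infinitely many associated primes \cite{Ma26b}. We remove both the ramification and the finiteness hypotheses.

\begin{theoremM}
Let $R$ be any regular local ring of dimension $d$ and let $I$ be a proper ideal.
\begin{enumerate}
\item If $\depth(R/I)\geq 3$, then $\cd(I)\leq d-3$.
\item If $R$ has mixed characteristic and $\depth(R/I)\geq 4$, then $\cd(I)\leq d-4$.
\item If $R$ has mixed characteristic $(0,p)$ and $p\in\sqrt I$, then $\cd(I)\leq d-\depth(R/I)$.
\end{enumerate}
\end{theoremM}

Since $(*_5)$ fails in mixed characteristic (Remark~\ref{rmk: sharp}), this determines in every characteristic the values of $g$ for which $(*_g)$ always holds. The Main Theorem is deduced from Theorems~\ref{thm: zero} and~\ref{thm: mixed}. The second of these extends Ma's statement about $\Q$-vector spaces to ramified rings, except possibly in one cohomological degree when $\depth(R/I)\geq 5$. We do not settle that remaining case.

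In the ramified case we write $R=A/(f)$ with $A$ unramified. The problem is to show that $f$ acts surjectively on a certain local cohomology module $M$ of $A$. When $M$ is $p$-power torsion it has a Frobenius structure, and a short argument with minimal roots suffices. In general we use Bhatt's theorem on absolute integral closures \cite{Bha20} to construct an $f$-divisible $D$-submodule $K\subseteq M$, a thickened version of the test modules of \cite{MS21,BMP+23}. Bavula's finite length theorem \cite{Bav09} lets us apply the Frobenius argument to the torsion of $M/K$. What is left is small enough to be treated with derivations. The idea of spreading a property from $\Ext$ to all of local cohomology by differential operators comes from \cite{Ma26}, which builds on \cite{BBLSZ14,ABL05}.

\section{The main result}

\subsection{Conventions}
Let $k$ be an algebraically closed field of characteristic $p$ and let $W=W(k)$. We write $N[a]$ and $N/a$ for the kernel and cokernel of $a$ on $N$, and $N_\tors$ for the $p$-power torsion of $N$. We call $N$ \emph{bounded} if it is killed by a power of $p$.

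On a polynomial or power series ring over $W$, let $\varphi$ be the lift of Frobenius that raises the variables to the $p$-th power. It is finite free. Put $\delta(a)=(\varphi(a)-a^p)/p$. In a local ring $(A,\m)$ carrying $\varphi$, an element $f\in\m$ is \emph{distinguished} if $\delta(f)$ is a unit. This holds if $f\in pA^\times+\m^2$. If $f$ is distinguished, then so is $\varphi(f)$, and induction gives
\begin{equation}\label{eq: phi}
\varphi^e(f)=f^{p^e}+pu_e\quad\text{with $u_e$ a unit, for all } e\geq 1.
\end{equation}
A $D$-module is a module over the ring of $W$-linear differential operators, including the divided powers $\partial^{[\alpha]}$. An operator of order $r$ maps $a^{j+r}N$ into $a^jN$. Hence $\bigcap_j a^jN$ is a $D$-submodule of any $D$-module $N$.

We use the following known results.
\begin{enumerate}
\item[(A)] Over $k[[x_1,\dots,x_d]]$, an $F$-finite $F$-module has finite length and has a root contained in all its other roots \cite[Theorems 3.2 and 3.5]{Lyu97}. Any root generates it as a $D$-module \cite[Corollary 4.4]{ABL05}. Here a root of $N$ is a finitely generated submodule $U\subseteq F^*U$ with $\bigcup_eF^{e*}U=N$.
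\item[(B)] Let $A$ be an unramified regular local ring of mixed characteristic with $\pd(A/\fa)\leq m$. Then $H^j_\fa(A)$ is a $\Q$-vector space for $j>m$. Moreover, the image of $\Ext^m_A(A/\fa,A)$ in $H^m_\fa(A)/p=H^m_\fa(A/p)$ contains a root. See \cite[Theorem 3 and the proof of Lemma 1]{Ma26}. In particular $H^m_\fa(A)\otimes\QZ=H^{m+1}_{\fa+(p)}(A)$.
\item[(C)] Let $(\Lambda,\m)$ be an excellent henselian local domain of residue characteristic $p$, with absolute integral closure $\Lambda^+$. Then $H^j_\m(\Lambda^+)=0$ for $j<\dim\Lambda$ \cite{HH92,Bha20}. The $p$-adic completion of $\Lambda^+$ is perfectoid \cite[\S3]{BIM19}.
\end{enumerate}

Let $A$ be a power series ring over $W$. A \emph{unit module} is a $p$-power torsion $D$-module $N$ with a $D$-linear isomorphism $N\cong\varphi^*N$. Then $N[p]$ is an $F$-module with its usual $D$-module structure. We call $N$ \emph{finite} if $N[p]$ is $F$-finite. The modules $H^j_\fb(A)$ with $p\in\fb$ are finite unit modules.

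For $p$-power torsion objects $N'\subseteq N$, writing $N'=\bigcup N'[p^l]$ shows that $\ell(N'/p)\leq\ell(N'[p])$, where $\ell$ denotes length. Hence
\begin{equation}\label{eq: length}
\ell\big((N/N')[p]\big)\leq 2\,\ell(N[p]).
\end{equation}
The same argument shows that unit submodules and quotients of finite unit modules are finite. By Taylor's formula, the pullback of a $p$-power torsion $D$-module along a ring map depends only on that map modulo $p$. So these notions do not depend on coordinates and are preserved by pullback.

\subsection{Three preliminary lemmas}
The first lemma substitutes for Kashiwara's lemma in the direction of $p$.

\begin{lemma}\label{lem: divisible}
Let $A=W[[x_1,\dots,x_d]]$ and let $f\in A$ be distinguished. If $N$ is a finite unit module that is $f$-power torsion, then $N/f$ is bounded.
\end{lemma}

\begin{proof}
By (A) the $F$-submodules $p^cN\cap N[p]$ stabilize. Induction on the order of an element then shows that $p^cN$ is $p$-divisible for large $c$. So we may assume that $N$ is $p$-divisible, and we prove that $N=fN$.

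Let $U$ be the minimal root of $N[p]$. Since $F^{e*}$ commutes with intersections, there is a smallest submodule $U_e$ with $U\subseteq F^{e*}U_e$. We have $U_e\subseteq U$. Also $U\subseteq F^*U\subseteq F^{e*}(F^*U_e)$, so $U_e\subseteq F^*U_e$. Thus $U_e$ is a root, and $U_e=U$.

Fix $j$ and choose a finitely generated $U'\subseteq N$ with $p^jU'=U$. For large $e$, the element $\varphi^e(f)$ acts on $U'$ as $pu_e$, by \eqref{eq: phi}. Therefore
\[
U\subseteq \varphi^e(f)^jN\cap N[p]=F^{e*}\big(f^jN\cap N[p]\big),
\]
and so $U=U_e\subseteq f^jN$. The $D$-module $\bigcap_jf^jN$ thus contains $U$, and by (A) it contains $N[p]$. As $N$ is $p$-divisible, $N[p]$ surjects onto $(N/f)[p]$. Hence $N/f=0$.
\end{proof}

The next lemma is the argument of Peskine and Szpiro \cite{PS73}, applied to a ring that need not be regular.

\begin{lemma}\label{lem: mod p}
Let $R$ be a Noetherian local ring with $\pd(R/I)\leq n$. Then $H^j_I(R/p)=0$ for $j>n$.
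\end{lemma}

\begin{proof}
Put $T=R/p$ and let $G$ be the reduction modulo $p$ of a minimal free resolution of $R/I$. The maps $T\to F^{e*}G\to T/I^{[p^e]}T$ dualize to
\[
R\Hom_T(T/I^{[p^e]}T,T)\to\Hom_T(F^{e*}G,T)\to T.
\]
The middle complex is acyclic outside $V(I)$ and is zero in degrees greater than $n$. Applying $R\Gamma_I$ shows that $\Ext^j_T(T/I^{[p^e]}T,T)\to H^j_I(T)$ is zero for $j>n$. Now take the colimit over $e$.
\end{proof}

\begin{lemma}\label{lem: algebraize}
Let $V$ be a field of characteristic zero or $V=W$. Let $\fa$ be a proper ideal of $A=V[[x_1,\dots,x_d]]$.
\begin{enumerate}
\item[(i)] There are a local ring $S$ essentially smooth over $V$, an ideal $\fa_1\subseteq S$, and an isomorphism $\widehat S\cong A[[t_1,\dots,t_s]]$ such that $\fa_1\widehat S+(t)=\fa\widehat S+(t)$ and $\pd(S/\fa_1)\leq\pd(A/\fa)$.
\item[(ii)] Suppose that $V=W$ and that $\fa$ contains an element $f\in p+(x)^2$. Then we can take $S=W[y_1,\dots,y_N]_{(p,y)}$, with a distinguished element $f_1\in\fa_1$ that reduces to a unit multiple of $f$ modulo $(t)$.
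\end{enumerate}
\end{lemma}

\begin{proof}
By Popescu's theorem \cite{Pop86}, $A$ is a filtered colimit of smooth $V[x]$-algebras. A minimal free resolution of $A/\fa$ descends, as a complex, to one of them. Let $S$ be the localization of that algebra at the preimage of the maximal ideal of $A$. Then $\widehat S=A[[t]]$, where $(t)$ is the kernel of $\widehat S\to A$. The descended complex is acyclic modulo the regular sequence $t$, so it is acyclic. It resolves the required $S/\fa_1$.

In (ii) we may also descend $f$ to an element $f_1\in\fa_1\cap(p+(x)^2S)$. Put $N=d+s$. The ring $S/f_1$ is the local ring at a closed point $z$ of an integral flat projective $W$-scheme $X$. The special fiber $X_k$ has dimension $N-1$, and embedding dimension $N$ at $z$. Take $N$ general forms of large degree vanishing at $z$. They cut out the reduced point $z$ on $X_k$. Together with a form of the same degree not vanishing at $z$, they define a finite map $X\to\mathbb P^N_W$ whose fiber over the image of $z$ is that reduced point. By Nakayama's lemma $W[y]_{(p,y)}\to S/f_1$ is surjective. Lifting the $y_i$ gives an isomorphism $W[[y]]\cong\widehat S$, because $f_1\in(p)+\m_S^2$. Now replace $\fa_1$ by the preimage of $\fa_1/(f_1)$ in $W[y]_{(p,y)}$, and $f_1$ by a generator of the kernel of the surjection.
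\end{proof}

\subsection{Absolute integral closures}
The following proof adapts the Euler characteristic method used for torsion in local Picard groups; compare \cite{Kol13}.

\begin{lemma}\label{lem: torsor}
Let $(\Lambda,\m)$ be a strictly henselian Noetherian local ring of residue characteristic $p$ and depth at least $3$. Then every $\Z/p$-torsor on its punctured spectrum $U$ is trivial.
\end{lemma}

\begin{proof}
Put $G=\Z/p$ and $U'=U\times_{\Spec\Lambda}\Spec\Lambda[G]$. Extend a vector bundle on $U'$ to a finite $\Lambda[G]$-module $N$. The Tate cohomology of $N$ has finite length, and we set
\[
\theta(N)=\ell\big(\widehat H^0(G,N)\big)-\ell\big(H^1(G,N)\big).
\]
This is additive and vanishes on modules of finite length. So it defines a homomorphism $\theta\colon K_0(U')\to\Z$, and $\theta(1)=0$.

Let $\pi\colon\widetilde U\to U$ be a nontrivial torsor. Then $\mathcal L=\pi_*\mathcal O$ is a line bundle on $U'$. It is induced from the torsor along $G\to\Lambda[G]^\times$, so $[\mathcal L]^p=1$. As $U'$ is quasi-affine of finite dimension, $[\mathcal L]-1$ is nilpotent in $K_0(U')$. It is therefore torsion, and $\theta(\mathcal L)=0$.

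On the other hand, $\mathcal L$ embeds in a free $\mathcal O_U$-module, so $\Lambda'=\Gamma(\widetilde U,\mathcal O)$ is finite over $\Lambda$. It is local because $\widetilde U$ is connected, and $G$ acts trivially on its residue field. Hence the trace of $\Lambda'$ lies in $\m$, and $\widehat H^0(G,\Lambda')\neq0$. But $H^1(G,\Lambda')$ embeds in $H^1(U,\mathcal O)=0$. Thus $\theta(\mathcal L)>0$, a contradiction.
\end{proof}

Let $(\Lambda,\m)$ be an excellent henselian local ring of residue characteristic $p$. Consider the additive category whose objects are formal finite sums of $\Lambda$-algebras and whose morphisms are matrices of formal $\Z$-linear combinations of $\Lambda$-algebra maps. A \emph{$\nu$-admissible complex} is a complex
\[
C^\bullet=(C^0\to C^1\to C^2)
\]
in this category with two properties. First, each $C^j$ is a (possibly empty) sum of rings $(\Lambda/\fp)^+$ with $\dim(\Lambda/\fp)\geq\nu-j$. Second, the differential kills the diagonal map $\Lambda\to C^0$.

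Any functor from these rings to abelian groups, or to complexes, can be applied termwise to $C^\bullet$. By (C) we have $H^j_\m(C^\bullet)=0$ for $j<\nu$, and $H^j_\m(C^\bullet/p)=0$ for $j<\nu-1$.

\begin{lemma}\label{lem: detect}
Suppose moreover that $\Lambda$ is strictly henselian of depth at least $i+1$, where $0\leq i\leq2$. Let $c\in H^i_\m(\Lambda/p)$ be nonzero and fixed by Frobenius. Then $c$ has nonzero image in $H^i_\m(C^\bullet/p)$ for some $(i+1)$-admissible complex $C^\bullet$.
\end{lemma}

\begin{proof}
Put $Z=\Spec\Lambda$. For a scheme or ring $Y$ over $\Lambda$, let $Y_s$ be the locus $p=0$, and let $Y^\circ$ be the complement of the fiber over $\m$. By the Artin--Schreier sequence, $c$ lifts to a nonzero \'etale class $\tilde c\in H^i_\m(Z_s,\Fp)$. The same sequence and (C) give
\begin{equation}\label{eq: etale}
H^j_\m(C_s,\Fp)=0\quad\text{for } C=(\Lambda/\fp)^+ \text{ and } j<\dim C-1.
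\end{equation}
They also show that $H^i_\m(C_s^\bullet,\Fp)\to H^i_\m(C^\bullet/p)$ is injective for $(i+1)$-admissible $C^\bullet$. So we suppose that $\tilde c$ dies in every such $H^i_\m(C_s^\bullet,\Fp)$, and derive a contradiction. All components of $Z$ have dimension at least $i+1$. In particular $\tilde c$ dies on $(\Lambda/\fp)^+$ for each minimal prime $\fp$.

\emph{Case $i=0$.} Here $Z_s$ must be a point and $\tilde c$ is a nonzero constant. It does not die on $(\Lambda/\fp)^+$.

\emph{Case $i=1$.} Here $\tilde c$ is a locally constant function on $Z_s^\circ$, modulo constants. By our assumption it is constant on $Y_s^\circ$ for each component $Y$ of $Z$. Suppose that two components meet in $Z^\circ$. If they meet in $Z_s^\circ$, the two constants agree. Otherwise they contain a curve $V(\fq)$ with $p\notin\fq$. Let $C_1,C_2$ be their absolute integral closures, and form the $2$-admissible complex $C_1\oplus C_2\to C'=(\Lambda/\fq)^+$. The image of $\tilde c$ is the difference of the two constants, viewed in $H^0_\m(C'_s,\Fp)=\Fp$. This group injects into $H^1_\m(C_s^\bullet,\Fp)$ by \eqref{eq: etale}, so the constants agree again. Since $Z^\circ$ is connected \cite{Har62}, we get $\tilde c=0$.

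\emph{Case $i=2$.} Here $\tilde c$ is a torsor on $Z_s^\circ$. We extend it to $Z^\circ$, which contradicts Lemma~\ref{lem: torsor}. Choose a finite surjection $Z_0\to Z$, where $Z_0$ is a disjoint union of normal integral covers of the components, together with a trivialization of $\tilde c$ on $(Z_0)_s^\circ$. Put $Z_1=Z_0\times_ZZ_0$. We obtain a locally constant cocycle $\epsilon\colon(Z_1)_s^\circ\to\Fp$. Finite \'etale covers descend along finite surjections \cite[IX, 4.7]{SGA1}. So it suffices to extend $\epsilon$ to a locally constant cocycle on $Z_1^\circ$.

Let $Y\subseteq Z_1$ be closed and integral of dimension at least $2$, and put $C'=\mathcal O(Y)^+$. Extend the two projections to maps $C_1,C_2\to C'$ from absolute integral closures of components of $Z_0$. The complex $C_1\oplus C_2\to C'$ is $3$-admissible. The image of $\tilde c$ is the class of $\epsilon$ in $H^1_\m(C'_s,\Fp)$, and this group injects into $H^2_\m(C_s^\bullet,\Fp)$ by \eqref{eq: etale}. Hence $\epsilon$ has a constant value $\epsilon(Y)$ on the nonempty set $Y_s^\circ$. Assign this value to the generic point of $Y$. Now $\epsilon$ is defined everywhere except at the generic points of curves not contained in $V(p)$. Where it is defined, it is invariant under specialization, and hence satisfies the cocycle identity.

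Let $V(\fq)\subseteq Z$ be a curve with $p\notin\fq$, and put $C''=(\Lambda/\fq)^+$. Form a graph whose vertices are the $\Lambda$-algebra maps $b\colon\mathcal O(Z_0)\to C''$. It has an edge from $b$ to $b'$, of weight $\epsilon(Y)$, for each $Y$ as above that contains $(b,b')$. The strict henselization of $\Lambda_\fq$ has depth at least $2$, so its punctured spectrum is connected. Therefore the graph is connected.

We claim that every cycle has total weight zero. Let $b_1,\dots,b_r$ be its vertices and $Y_1,\dots,Y_r$ its edges, indexed modulo $r$. Let $C_j$ be the absolute integral closure of the component of $Z_0$ containing $b_j$, and put $C_j'=\mathcal O(Y_j)^+$. Extend $b_j$ to $C_j\to C''$, and extend $(b_j,b_{j+1})$ to $C_j'\to C''$. Since $Z_0$ is normal, any two extensions of $b_j$ differ by an automorphism of $C_j$ over $Z_0$. So the two projections extend to maps $C_j,C_{j+1}\to C_j'$ over $C''$. Taking differences and then the sum gives a $3$-admissible complex
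\[
\textstyle\bigoplus_jC_j\to\bigoplus_jC_j'\to C''.
\]
The image of $\tilde c$ is $\pm\sum_j\epsilon(Y_j)\in H^0_\m(C''_s,\Fp)=\Fp$. This group injects into $H^2_\m(C_s^\bullet,\Fp)$ by \eqref{eq: etale}, which proves the claim.

Finally, define $\epsilon(b,b')$ as the weight of any path from $b$ to $b'$. This depends only on the underlying point of $Z_1$. The resulting function on $Z_1^\circ$ is a cocycle. It is invariant under specialization, and so it is locally constant.
\end{proof}

We now come to the main construction.

\begin{proposition}\label{prop: key}
Let $\fa$ be a proper ideal of $S=W[y_1,\dots,y_N]_{(p,y)}$ with $\pd(S/\fa)\leq m$, and let $f\in\fa$ be distinguished. There is an algebraically closed field $k'\supseteq k$ with the following property. Put $A=W(k')[[y]]$ and $M=H^m_\fa(A)$. Then $M$ has a $D$-submodule $K$ such that
\begin{enumerate}
\item[(i)] $K=fK$;
\item[(ii)] $(M/K)_\tors/f$ is bounded;
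\item[(iii)] $(M/K)\otimes\QZ$ is a unit quotient of $H^{m+1}_{\fa+(p)}(A)$, supported at primes of height at least $m+4$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the cone over the projective closure, so that the submodules we construct will be graded. Let $P=W[x_0,\dots,x_N]$ with $y_i=x_i/x_0$, and let $(B,\n)$ be its completion at $(p,x_0,\dots,x_N)$. Replace $\fa$ and $f$ by their homogenizations. Put $\fb=\fa+(p)$ and $\fq=(p,x_1,\dots,x_N)B$. In $B_\fq$ the element $f$ is distinguished, and $\pd(B_\fq/\fa B_\fq)\leq m$.

Let $k'$ be an algebraic closure of $k((x_0))$. The assignments $x_0\mapsto[x_0]$ and $x_i\mapsto[x_0]y_i$ give a flat local map $B_\fq\to A$ compatible with $\varphi$. We construct $K$ inside $H^m_\fa(B)$, which we denote by $M$ in this proof, and then pull it back to $A$. Put $\nu=N+2-m$ and write ${}^\vee$ for the Matlis dual over $B$. Local duality gives
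\[
M=\varinjlim_rH^\nu_\n(P/\fa^r)^\vee,\qquad H^{m+1}_\fb(B)=\varinjlim_rH^{\nu-1}_\n(P/\fb^r)^\vee .
\]

\emph{Step 1: construction of $K$.} Let $C=(B/\fp)^+$ with $\fp\supseteq\fa$, and let $\widehat C$ be its $p$-adic completion. Put
\[
P_C=A_{\inf}(\widehat C)\otimes_WP,\qquad \fj=\ker(P_C\to\widehat C).
\]
Both are functorial in $C$, and $\fa P_C\subseteq\fj$. Let $\xi$ generate the kernel of $A_{\inf}(\widehat C)\to\widehat C$, and choose compatible systems $x_i^\flat$ of $p$-power roots of the $x_i$ in $C$. Then $\fj$ is generated by the regular sequence consisting of $\xi$ and the $x_i-[x_i^\flat]$. So $\fj^a/\fj^{a+1}=\Sym^a(\fj/\fj^2)$ is a finite free $\widehat C$-module.

For a $\nu$-admissible complex $C^\bullet$ over $B/\fa B$, let $X_r=P_{C^\bullet}/\fj^r$. This complex receives a map from $P/\fa^r$, and (C) gives $H^j_\n(X_r)=0$ for $j<\nu$. Define
\[
\cT_r=\bigoplus_{C^\bullet}H^\nu_\n(X_r)^\vee,\qquad \cT=\varinjlim_r\cT_r,
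\]
where the sum is over all isomorphism classes of $\nu$-admissible complexes. Let $K_r$ and $K$ be the images of $\cT_r$ and $\cT$ in $M$. The map $\cT_r\to M$ factors through $\Ext^m_B(B/\fa^rB,B)$, so $K_r$ is finitely generated.

Differential operators on $P$ act on $P_C$, functorially in $C$, and an operator of order $a$ maps $\fj^{r+a}$ into $\fj^r$. They therefore act on the inverse system of \v Cech complexes that computes $H^\nu_\n(X_r)$. On $\n$-torsion modules we have ${}^\vee=\Hom_W(-,W[1/p]/W)$, so transposition makes $\cT$ a $D$-module. The same recipe applied to $P/\fa^r$ gives the usual structure on $M$. Hence $K$ is a $D$-submodule of $M$.

We have $H^{\nu-1}_\n(X_r\Lotimes\Z/p^l)=H^\nu_\n(X_r)[p^l]$. The system $X_r\Lotimes\Z/p^l$ is pro-isomorphic to the system $P_{C^\bullet}/(p,\fj)^r$. Therefore
\[
\cT\otimes\QZ=\varinjlim_rU_r,\qquad\text{where}\quad U_r=\bigoplus_{C^\bullet}H^{\nu-1}_\n\big(P_{C^\bullet}/(p,\fj)^r\big)^\vee .
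\]
Frobenius is bijective on $A_{\inf}(\widehat C)$, so $\varphi\otimes\varphi$ induces a $D$-linear isomorphism $\varphi^*P_C\cong P_C$. It carries $\varphi^*(p,\fj)$ onto an ideal lying between $(p,\fj)$ and a power of $(p,\fj)$. Both $H_\n$ and ${}^\vee$ commute with $\varphi^*$. We thus obtain maps $U_r\to\varphi^*U_r$ that make $\cT\otimes\QZ$ a unit module. Since $P\to P_C$ commutes with $\varphi$, the composite
\[
\rho\colon\cT\otimes\QZ\twoheadrightarrow K\otimes\QZ\to M\otimes\QZ\hookrightarrow H^{m+1}_\fb(B)
\]
is a morphism of unit modules.

\emph{Step 2: proof of} (i). Write $f([x^\flat])=c\xi$ in $A_{\inf}(\widehat C)$. Applying $\delta$ shows that $\delta(f)=c^p\delta(\xi)$ in $C/p$. Now $c$ is a coordinate of the class of $f$ in $\fj/\fj^2$. Hence the multiplication maps
\[
f\colon\Sym^{a-1}(\fj/\fj^2)\to\Sym^a(\fj/\fj^2)
\]
become split injective over $(C/p)_\fq$. If $Y$ is the cone of one of these maps, it follows from (C) that $H^j_\n(Y\Lotimes\Fp)^\vee$ vanishes at $\fq$ for $j<\dim C-1$.

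The cone $Y_r$ of $f\colon X_r\to X_{r+1}$ is filtered termwise by such cones. So $H^{\nu-2}_\n(Y_r\Lotimes\Fp)^\vee$ vanishes at $\fq$, and $f\colon\cT_{r+1}/p\to\cT_r/p$ is surjective at $\fq$. This gives $K_r=fK_{r+1}+pK_r$ at $\fq$. By Nakayama's lemma $K_r=fK_{r+1}$ at $\fq$, which proves (i).

\emph{Step 3: proof of} (ii). For $\lambda\in k^\times$ let $\sigma_\lambda$ be the automorphism $x_i\mapsto[\lambda]x_i$ of $B$. Call a submodule \emph{graded} if it is stable under every $\sigma_\lambda$. If $H$ is a graded $P$-module, the graded submodules of $B\otimes_PH$ are exactly those extended from graded submodules of $H$. Indeed, one reduces to finitely generated $H$, where submodules are closed, and extracts homogeneous components by a Vandermonde argument. Twisting by $\sigma_\lambda$ permutes the admissible complexes. So $\sigma_\lambda$ lifts from $M$ to $\cT$, and $K$ is graded.

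The image of $K$ in $M[1/p]$ is thus $B\otimes_PK'$ for a graded $D$-submodule $K'$ of $H=H^m_\fa(P[1/p])$. The module $H$ is holonomic over the Weyl algebra. It has an exhaustive filtration $H_a$, compatible with the Bernstein filtration, with $\dim H_a=O(a^{N+1})$. The subspaces $(K'\cap H_a)/p$ filter $K'/p$ compatibly with the Bernstein filtration, and have dimension at most $\dim H_a$. A $D$-module over $k[x_0,\dots,x_N]$ with such a filtration has finite length; see \cite{Bav09} and \cite[Theorem 3.5]{Lyu11}. We conclude that
\begin{equation}\label{eq: finite}
\text{each $(K\otimes\QZ)[p^l]$ has finite length as a graded $D$-module.}
\end{equation}

Let $\cR=\ker\rho$, which is a unit module. Let $\cR_0\subseteq\cR$ be the kernel of $\cT\otimes\QZ\to K\otimes\QZ$. For $e\geq1$ define the $D$-submodule
\[
\cR_e=\ker\Big(\cR\to\prod_{e'\geq e,\ j\geq1}\cR_\fq/\varphi^{e'}(f)^j\Big).
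\]
Then $\varphi^*\cR_e=\cR_{e+1}$ for $e\geq1$. The module $\cR_0$ is a quotient of $\ker(\cT\to K)[1/p]$, which is $f$-power torsion. By \eqref{eq: phi}, each $\varphi^e(f)$ with $e\geq1$ acts bijectively on the localization of the latter module at $\fq$. Hence
\[
\cR_0\subseteq\cR_1\subseteq\cR_2\subseteq\cdots .
\]
The $\varphi^e(f)$ are homogeneous, so the image of $\cR_e[p^l]$ in $K\otimes\QZ$ is graded. By \eqref{eq: finite} these images stabilize as $e$ grows. Since $\cR_0\subseteq\cR_e$, we get $\cR_e[p^l]=\cR_{e+1}[p^l]$ for large $e$. Faithful flatness of $\varphi$ now gives $\cR_1[p^l]=\cR_2[p^l]$. This holds for all $l$, so $\cR_1=\varphi^*\cR_1$ and $\cR/\cR_1$ is a unit module.

This unit module is finite. To see this, intersect $\cR$ with the image of $U_r$, and let $V_r$ be the image of the intersection in $\cR/\cR_1$. Then $V_r$ is graded and $V_r\subseteq\varphi^*V_r$. It is finitely generated, because the image of $U_r$ in $K\otimes\QZ$ lies in the image of $K_r\otimes p^{-r}\Z/\Z$. So $V_r[p]$ is a root of an $F$-finite submodule of $(\cR/\cR_1)[p]$. These submodules are graded $D$-submodules and their union is $(\cR/\cR_1)[p]$. By \eqref{eq: finite} and \eqref{eq: length}, one of them is the whole module.

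Put $\cR_A=A\otimes_B\cR$. Apply Lemma~\ref{lem: divisible} to $A\otimes_B(\cR/\cR_1)$ and the distinguished element $\varphi(f)$. As $\cR_1$ maps into $\varphi(f)\cR_A$, we find that $\cR_A/\varphi(f)=\varphi^*(\cR_A/f)$ is bounded. Hence $\cR_A/f$ is bounded. Finally, there is an exact sequence
\[
H^m_\fb(B)\to(M/K)_\tors\to\cR/\cR_0\to0,
\]
because $H^m_\fb(B)$ surjects onto $M_\tors$ and $\cR/\cR_0$ is the kernel of $K\otimes\QZ\to M\otimes\QZ$. Applying Lemma~\ref{lem: divisible} to $H^m_\fb(A)$ completes the proof of (ii).

\emph{Step 4: proof of} (iii). Let $\cE$ be the cokernel of $\rho$, a finite unit module. By (B) it agrees with $(M/K)\otimes\QZ$ at $\fq$. The image of $\rho$ is $p$-divisible, so the map of $F$-modules $H^m_\fa(B/p)\to\cE[p]$ is surjective. Let $G$ be its kernel. Then $G$ contains the image of $H^{\nu-1}_\n(C^\bullet/p)^\vee\subseteq U_1$ for every $\nu$-admissible $C^\bullet$.

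We first pass to finite covers. Write $C^\bullet$ as a filtered union of complexes $C_\alpha^\bullet$ of the same shape, made of finite $B$-subalgebras. Put
\[
E_\alpha=\Ext^m_{B/p}(C^\bullet_\alpha/p,B/p)=H^{\nu-1}_\n(C_\alpha^\bullet/p)^\vee .
\]
Frobenius acts on $C^\bullet_\alpha/p$, so the image of $E_\alpha$ in $H^m_\fa(B/p)$ is a root of an $F$-submodule $G_\alpha$. By (A) the $G_\alpha$ stabilize, and the images of all the $E_\alpha$ contain the minimal root of the stable value. Inverse limits of finitely generated $B$-modules are exact, as $B$ is complete. So this minimal root lies in the image of $\varprojlim E_\alpha=H^{\nu-1}_\n(C^\bullet/p)^\vee$. Therefore
\begin{equation}\label{eq: finite cover}
G_\alpha\subseteq G\quad\text{for large }\alpha.
\end{equation}

Suppose that $\fp\subseteq\fq$ is a minimal prime of the support of $\cE$ with $\height\fp\leq m+3$. Since $H^m_\fa(B/p)_\fp\neq0$, we have $\height\fp=m+1+i$ with $0\leq i\leq2$. Let $\Lambda$ be the strict henselization of $(B/\fa B)_\fp$; its depth is at least $i+1$. Let $T$ be the completed strict henselization of $(B/p)_\fp$.

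The $F$-finite module $T\otimes\cE[p]$ is nonzero and supported at the closed point. The residue field is separably closed, so as an $F$-module it is a sum of copies of the injective hull $E_T$. We obtain a nonzero map of $F$-modules $H^m_\fa(T)\to E_T$ that kills $G$. Restrict it to $\Ext^m_T(T/\fa T,T)$, whose image is a root. By local duality, the restriction is a nonzero Frobenius-fixed class $c\in H^i_\fp(\Lambda/p)$.

By Lemma~\ref{lem: detect}, $c$ survives on an $(i+1)$-admissible complex $C^\bullet_\Lambda$ over $\Lambda$. Replace each ring in $C_\Lambda^\bullet$ by the integral closure of $B$ in it. The result $C^\bullet$ is $\nu$-admissible over $B/\fa B$, because $i+1+\dim(B/\fp)=\nu$. By \eqref{eq: finite cover} and local duality, $c$ dies in $H^i_\fp(\Lambda\otimes_BC^\bullet_\alpha/p)$ for large $\alpha$. It therefore dies in $H^i_\fp(C_\Lambda^\bullet/p)$, a contradiction.
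\end{proof}

The last lemma handles the part of $M/K$ that the proposition does not control.

\begin{lemma}\label{lem: constants}
Let $(A,\m)=W[[x_1,\dots,x_d]]$ and let $f\in p+(x)^2$. Let $N$ be a $p$-divisible $\m$-power torsion $D$-module with finite-dimensional socle. Let $Y\subseteq N[f]$ be a $p$-divisible submodule that contains the socle and is stable under all $W$-derivations of $A$ preserving $(f)$. Then $Y=N[f]$.
\end{lemma}

\begin{proof}
Put $R=A/f$ and let $N_0\subseteq N$ be the submodule killed by $(x)$. As a $D$-module, $N\cong H^d_{(x)}(A)\otimes_WN_0$. So $N_0\cong(W[1/p]/W)^r$ and $N\cong E_A^r$ for some $r$. The Matlis dual of $N[f]$ is then $R^r$. The annihilator $Y^\perp$ of $Y$ lies in $\m R^r$ and is stable under derivations acting coordinatewise. The quotient $R^r/Y^\perp$ has no $p$-torsion.

The domain $R[1/p]$ is regular of characteristic zero, so by the Jacobian criterion it has no nonzero proper ideal stable under derivations. Apply this to the annihilator of the torsion submodule of $(R^r/Y^\perp)[1/p]$. It follows that $R^r/Y^\perp$ is torsion-free over $R$.

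Suppose that $Y^\perp\neq0$. Let $v$ be a vector in the reduced echelon basis of $Y^\perp\otimes_R\operatorname{Frac}R$. Every derivation kills $v$. The entries of $v$ are therefore algebraic over $W[1/p]$, as one sees by differentiating their minimal polynomials over a Noether normalization $W[[z_1,\dots,z_{d-1}]]$ of $R$. Divide $v$ by an entry of least $p$-adic valuation. Now all entries are integral over $W$, hence lie in $R$, and one of them equals $1$. Torsion-freeness gives $v\in Y^\perp\subseteq\m R^r$, which is absurd.
\end{proof}

\subsection{The vanishing theorems}
We begin with equal characteristic zero, which is also needed for the generic fiber in mixed characteristic.

\begin{theorem}\label{thm: zero}
Let $R$ be a regular local ring of dimension $d$ containing $\Q$, and let $I$ be a proper ideal. Then $\cd(I)\leq\max\{\pd(R/I),\,d-3\}$.
\end{theorem}

\begin{proof}
For rings essentially of finite type over a field this is known. By the Auslander--Buchsbaum formula, it amounts to $(*_g)$ for $g\leq2$ together with \cite[Corollary 2.8]{DT16}.

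In general we may assume that $R$ is complete. Let $n$ be the stated maximum. Take $S$, $\fa_1$ and $\widehat S=R[[t_1,\dots,t_s]]$ from Lemma~\ref{lem: algebraize}(i). Apply the known case to the localizations of $S$. For $j>n$ it shows that $H^j_{\fa_1}(S)$ is supported at primes of height at least $j+3$. So the support of $H^j_{\fa_1}(\widehat S)$ has dimension at most $d+s-j-3\leq n+s-j$. By Grothendieck vanishing,
\[
H^a_{(t)}\big(H^j_{\fa_1}(\widehat S)\big)=0\quad\text{whenever } a+j>n+s.
\]
This also holds for $j\leq n$, since then $a>s$. Hence $H^{j+s}_{\fa_1+(t)}(\widehat S)=0$ for $j>n$. This module equals $H^j_I(R)\otimes_RH^s_{(t)}(R[[t]])$, which is a direct sum of copies of $H^j_I(R)$.
\end{proof}

\begin{theorem}\label{thm: mixed}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$ and dimension $d$. Let $I$ be a proper ideal and let $n\geq d-\depth(R/I)$. Then $H^j_I(R)$ is a $\Q$-vector space for all $j>n+1$. So is $H^{n+1}_I(R)$ if one of the following holds:
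\begin{enumerate}
\item[(i)] $H^n_I(R[1/p])=0$;
\item[(ii)] $n\geq d-4$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem: mod p} and the long exact sequence for multiplication by $p$. For the second, (B) lets us assume that $R$ is ramified. After a faithfully flat extension we have $R=A/f$, where $A=W[[x_1,\dots,x_d]]$ and $f\in p+(x)^2$. Let $\fa\subseteq A$ be the preimage of $I$ and put $m=n+1$, so that $\pd(A/\fa)\leq m$.

In case (i), put $A_1=A$ and $\fa_1=\fa$. In case (ii), take $A_1=\widehat S=A[[t_1,\dots,t_s]]$ and $f_1\in\fa_1$ from Lemma~\ref{lem: algebraize}(ii), and enlarge $k$ as in Proposition~\ref{prop: key}. In both cases put
\[
M=H^m_{\fa_1}(A_1),\qquad Q=M\otimes_{A_1}R .
\]
We have $R\Gamma_I(R)=R\Gamma_{\fa_1}(A_1)\Lotimes_{A_1}R$. By (B), $p$ acts invertibly on $\tau^{>m}R\Gamma_{\fa_1}(A_1)$. The complex $\tau^{\leq m}R\Gamma_{\fa_1}(A_1)\Lotimes_{A_1}R$ lies in degrees at most $m$, and its cohomology in degree $m$ is $Q$. So it suffices to prove that $Q=0$. The same description gives $Q/p=H^m_I(R/p)$, which vanishes by Lemma~\ref{lem: mod p}. It is therefore enough to show that $Q$ is bounded.

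In case (i), the module $M[1/p][f]$ is a quotient of $H^n_I(R[1/p])=0$. As $M$ is $f$-power torsion, we get $M[1/p]=0$. Thus $M$ is a quotient of $H^m_{\fa+(p)}(A)$, and $Q=M/f$ is bounded by Lemma~\ref{lem: divisible}.

In case (ii), let $K\subseteq M$ be given by Proposition~\ref{prop: key}. Put
\[
\cE=(M/K)\otimes\QZ,\qquad L=(M/K)\otimes_{A_1}A,\qquad L'=L/L_\tors .
\]
Then $Q=L/f$, by part (i) of the proposition. The module $L_\tors$ is an extension of a quotient of $\Tor_1^{A_1}(\cE,A)$ by a quotient of $(M/K)_\tors$. This $\Tor$ module is a unit module over $A$. It is finite, because its $p$-torsion is a quotient of $\Tor_1^{A_1/p}(\cE[p],A/p)$ and derived pullback preserves $F$-finiteness \cite[\S6]{EK04}. By Lemma~\ref{lem: divisible} and part (ii) of the proposition, $L_\tors/f$ is bounded. It remains to prove that $L'=fL'$.

Let $N=L'\otimes\QZ=\cE/(t)\cE$, a $p$-divisible finite unit module over $A$. We claim that $N$ is supported at the maximal ideal. The module $N$ embeds in $H^s_{(t)}(\cE)$, since each map
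\[
(t_1\cdots t_s)^{a}\colon\cE/(t)\cE\to\cE/(t_1^{a+1},\dots,t_s^{a+1})\cE
\]
has the left inverse $\partial_{t_1}^{[a]}\cdots\partial_{t_s}^{[a]}$. A nonmaximal prime $\fp$ of $A$ has height at most $d\leq m+3$. By part (iii) of the proposition, the localization of $\cE$ at $\fp+(t)$ has support of dimension less than $s$. So $H^s_{(t)}(\cE)$ vanishes there, and the claim follows.

The module $L'[1/p]$ is $f$-divisible. Indeed, as $R[1/p]$ is regular, there is a derivation $\partial$ of $A[1/p]$ with $\partial f\equiv1$ modulo $f$. If $f^az=0$, then $f^{a-1}(az+f\partial z)=0$, and we conclude by induction on $a$. The sequence $0\to L'\to L'[1/p]\to N\to0$ therefore gives
\[
L'/f=N[f]/Y,\qquad\text{where } Y=\operatorname{Image}\big(L'[1/p][f]\to N[f]\big).
\]
The submodule $Y$ is $p$-divisible and stable under derivations preserving $(f)$. By Lemma~\ref{lem: constants}, it suffices to show that $Y$ contains the socle $V$ of $N$.

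If $\eta\in M$ comes from $\Ext^m_{A_1}(A_1/\fa_1A_1,A_1)$, then $f_1\eta=0$, so the image of $\eta/p$ in $N$ lies in $Y$. The map $(M/p)\otimes_{A_1}A\to N[p]$ is a surjection of $F$-modules, because $(M\otimes_{A_1}A)\otimes\QZ\to N$ is onto with $p$-divisible kernel. By (B), $Y$ thus contains a root $U$ of $N[p]$. For large $e$ we have $V\subseteq F^{e*}U$. Also $V\subseteq F^{e*}V$, since the latter is the submodule of $N[p]$ killed by $(x)^{[p^e]}$. Hence $V\subseteq F^{e*}(U\cap V)$. The socle of $F^{e*}(U\cap V)$ has dimension $\dim_k(U\cap V)$, so $V\subseteq U\subseteq Y$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $R$ contains a field, part (1) follows from \cite{PS73} and Theorem~\ref{thm: zero}. Suppose that $R$ has mixed characteristic, and put $n=\max\{\pd(R/I),d-4\}$. By Theorem~\ref{thm: mixed}(ii), we have $H^j_I(R)=H^j_I(R[1/p])$ for $j>n$. The local rings of $R[1/p]$ have dimension at most $d-1$, so these modules vanish by Theorem~\ref{thm: zero}. Thus $\cd(I)\leq n$, which gives (1) and (2). For (3), apply Theorem~\ref{thm: mixed}(i) with $n=d-\depth(R/I)$, noting that every $H^j_I(R)$ is $p$-power torsion.
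\end{proof}

\begin{remark}\label{rmk: sharp}
The constants $3$ and $4$ are optimal. Let $I$ be generated by the $2\times2$ minors of a generic $2\times3$ matrix. Over $\Q$ one has $d=6$, $\depth(R/I)=4$ and $H^3_I(R)\neq0$ \cite[Example 2.6]{Var13}. Over $\Z_p$ one has $d=7$, $\depth(R/I)=5$ and $H^3_I(R)\neq0$ \cite[Remark 4]{Ma26}. Flat base change to $\Z_p[\sqrt p]$ gives a ramified example, and adjoining variables gives examples of every larger depth.
\end{remark}

\begin{remark}
In mixed characteristic, put $n=d-\depth(R/I)$ and let $c$ be the cohomological dimension of $IR[1/p]$. Theorem~\ref{thm: mixed} shows that $\cd(I)\leq\max\{n,c\}$ whenever $c\neq n$, and that $\cd(I)\leq n+1$ when $c=n$. Applied to the localizations of $R$, it also shows that the $p$-power torsion of $H^{n+1}_I(R)$ is supported at primes of height at least $n+5$.
\end{remark}

We do not know whether this torsion always vanishes when $R$ is ramified and $\depth(R/I)\geq5$. The bound on the depth enters our proof only through the condition $i\leq2$ in Lemma~\ref{lem: detect}.

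\end{document}
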